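\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,microtype}
\usepackage[letterpaper,hmargin=1.20in,top=.90in,bottom=1.00in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title[Non-Einstein 4-manifolds inside the Miyaoka--Yau range]{Non-Einstein 4-manifolds inside the\\ Miyaoka--Yau range}
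\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve the constant in LeBrun's Seiberg--Witten obstruction to Einstein metrics by a universal positive amount. As a result there is a $q_0<1/3$ such that every rational $q$ with $q_0<|q|<1$ is the ratio $\sigma/\chi$ of infinitely many simply connected $4$--manifolds with no Einstein metric. We also give small examples with $|\sigma|/\chi=5/18$. The case of signature zero remains open.
\end{abstract}

\maketitle

\section{Introduction}

The Hitchin--Thorpe inequality rules out Einstein metrics on a closed $4$--manifold with $|\sigma|>\frac23\chi$. LeBrun asked whether \emph{every} rational number in $(-1,1)$ is the ratio $\sigma/\chi$ of a simply connected $4$--manifold with no Einstein metric~\cite{L01}. Simplicial volume is of no use here, and progress has come from Seiberg--Witten theory. LeBrun proved that the blow-up of a minimal surface of general type $X$ at $k$ points is not Einstein if $k\ge\frac23c_1^2(X)$, and then lowered the coefficient to $\frac{25}{57}$ and, in 2001, to $\frac13$~\cite{L96,L98,L01}. Kotschick used the obstruction to show that existence depends on the smooth structure~\cite{Kot}, and Ishida and LeBrun extended it to connected sums~\cite{IL}. See~\cite{L26} for a recent survey of the subject.

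As far as we know, the coefficient $\frac13$ has not been improved since, and it stops exactly at the boundary of the range $\chi>3|\sigma|$, in which the Miyaoka--Yau inequality holds strictly for both orientations. All simply connected non-Einstein $4$--manifolds previously known to us satisfy $\chi\le3|\sigma|+18$ (Remark~\ref{rem:barrier}). Here we show that this boundary can be crossed.

\begin{mainthm}\label{thm:main}
There is a universal constant $\varepsilon>0$ with the following property. If $(M,g)$ is a closed oriented Einstein $4$--manifold with $b_2^+\ge2$, then every monopole class $\ba$ of $M$ satisfies
\[
        2\chi(M)+3\sigma(M)\ \ge\ \bigl(\tfrac23+\varepsilon\bigr)(\ba^+)^2 .
\]
\end{mainthm}

\noindent LeBrun's inequality is the case $\varepsilon=0$. Corollary~\ref{cor:blowup} replaces his coefficient $\frac13$ by $\frac13-\varepsilon$. Corollary~\ref{cor:ratio} answers his question for all $|q|>q_0$, with $q_0<\frac13$. In particular, no inequality of the form $\chi\ge3|\sigma|+C$ is sufficient for the existence of an Einstein metric on a simply connected $4$--manifold. Some of the new examples are homeomorphic to K\"ahler--Einstein surfaces with $c_1^2>c_2$ (Remark~\ref{rem:KE}).

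Normalize the scalar curvature to $-12$. The loss in LeBrun's argument is then comparable to the squared $L^2$ distance from the self-dual Weyl curvature $W_+$ to the endomorphisms with eigenvalues $(-\frac12,\frac14,\frac14)$. By a theorem of Derdzi\'nski~\cite{Der}, no Einstein metric has this constant spectrum, and the strictness of the inequality was already known to LeBrun. What we need is a loss proportional to the volume. It has to hold on manifolds which may be arbitrarily collapsed and on which $W_-$ is not controlled. Two facts make this possible. The elliptic estimates for $W_+$ and $\nabla W_+$ involve neither $W_-$ nor the injectivity radius, and a certain quartic polynomial in $W_+$ is uniformly subharmonic wherever the spectrum is near the forbidden one. We compute the loss in Section~\ref{sec:loss}, bound it from below in Section~\ref{sec:gap}, and draw the topological conclusions in Section~\ref{sec:proofs}.

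\smallskip
The manifolds obtained in this way are very large. In the strip $\chi\le3|\sigma|+18$ the ratio $|\sigma|/\chi$ is lowest for the smallest building blocks, and Baykur has recently constructed symplectic $4$--manifolds homeomorphic to $\#_3(S^2\times S^2)$~\cite{Bay}. Feeding them into the method of Ishida and LeBrun gives the following.

\begin{mainthm}\label{thm:small}
The manifolds $\#_9\CP\,\#_\ell\CPb$ with $\ell\ge17$ and $\#_{12}\CP\,\#_\ell\CPb$ with $\ell\ge22$ each admit infinitely many pairwise nondiffeomorphic smooth structures which carry no Einstein metric.
\end{mainthm}

The lowest ratio here is $5/18$, attained by $\#_{12}\CP\,\#_{22}\CPb$. The proof is in Section~\ref{sec:small}.

\subsection*{Conventions}
Manifolds are smooth, closed, connected and oriented. We write $\chi$ for the Euler characteristic, $\sigma$ for the signature, and $\chi_h=(\chi+\sigma)/4$. When $b_2^+\ge2$, a \emph{monopole class} is the real first Chern class of a spin$^c$ structure whose Seiberg--Witten equations have a solution for every metric. For a given metric, $\ba^+$ is the self-dual part of the harmonic representative of $\ba$. From now on $W=W_+$, viewed as a trace-free symmetric endomorphism of $\Lambda^+$ with $|W|^2=\tr W^2$. The scalar curvature is $s$, and $\Delta=-\nabla^*\nabla$. For a metric ball $B=B(p,r)$ we put $B/n=B(p,r/n)$, and we use the averaged norms
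\[
        \|u\|_{q,B}=\Bigl(\frac1{\vol B}\int_B|u|^q\Bigr)^{1/q}.
\]
Constants are \emph{universal} unless a dependence is indicated.

\subsection*{What is not proved}
We do not answer LeBrun's question in full. The constant $\varepsilon$ could in principle be computed from the proof, but it would be very small, and we have not done so. Remark~\ref{rem:zero} says what would be needed for signature zero, and why our method cannot supply it.

\section{The loss in LeBrun's inequality}\label{sec:loss}

We use the following curvature estimate~\cite[Section~2]{L01}; see also~\cite{IL,L09}. If $\ba$ is a monopole class of $M$, then every metric on $M$ satisfies
\begin{equation}\label{eq:lebrun}
        \int_M\bigl(\tfrac23s+2\lambda_1\bigr)^2\ \ge\ 32\pi^2(\ba^+)^2,
\end{equation}
where $\lambda_1\le\lambda_2\le\lambda_3$ are the eigenvalues of $W$.

For the rest of this section and all of the next, $(M,g)$ is Einstein with $\Ric=-3g$, so that $s=-12$. The Gauss--Bonnet and signature formulas give
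\begin{equation}\label{eq:GB}
        4\pi^2(2\chi+3\sigma)=\int_M\bigl(6+2|W|^2\bigr).
\end{equation}

Let $\cV$ be the space of trace-free symmetric $3\times3$ matrices. Let $\cO\subset\cV$ be the compact set of matrices with eigenvalues $(-\frac12,\frac14,\frac14)$. Its elements are the matrices $\frac14I-\frac34ee^T$ with $e$ a unit vector, and they have squared norm $\frac38$. Since $\cO$ is invariant under $SO(3)$, the distance
\[
        d=\dist(W,\cO)
\]
is a continuous function on $M$. It satisfies
\begin{equation}\label{eq:Wd}
        |W|^2\le\tfrac34+2d^2 .
\end{equation}

\begin{lemma}\label{lem:loss}
Every monopole class $\ba$ satisfies
\[
        8\pi^2(\ba^+)^2\ \le\ 12\pi^2(2\chi+3\sigma)-5\int_Md^2 .
\]
\end{lemma}

\begin{proof}
Put $x=-\lambda_1$ and $y=\lambda_3-\lambda_2$, so that $|W|^2=\frac32x^2+\frac12y^2$. We have
\[
        \bigl|W-\tfrac14I+\tfrac34ee^T\bigr|^2=|W|^2+\tfrac38+\tfrac32\langle We,e\rangle .
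\]
Minimizing over $e$ gives $d^2=\frac32(x-\frac12)^2+\frac12y^2$. Therefore
\[
        3\bigl(6+2|W|^2\bigr)-(4+x)^2=8\bigl(x-\tfrac12\bigr)^2+3y^2\ \ge\ 5d^2 .
\]
Integrate this and use~\eqref{eq:GB} together with~\eqref{eq:lebrun}, which now reads $\int_M(4+x)^2\ge8\pi^2(\ba^+)^2$.
\end{proof}

We will need three standard consequences of the Einstein condition; see~\cite{Der} and~\cite[Chapters~13 and~16]{Besse}. First, the curvature of the bundle $\Lambda^+$ is self-dual and is given by $W+\frac{s}{12}I=W-I$. Second, $W$ is divergence free. In an oriented orthonormal frame $e_1,\dots,e_4$, with associated basis $\omega_1,\omega_2,\omega_3$ of $\Lambda^+$, this says that the quadruple $H_k=\nabla_{e_k}W$ lies in the linear space
\begin{equation}\label{eq:bianchi}
        \cB=\Bigl\{(H_1,\dots,H_4)\in\cV^4\ \Bigm|\ \sum_{k,i}(H_k)_{ij}\;\iota_{e_k}\omega_i=0\ \text{ for }j=1,2,3\Bigr\}.
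\end{equation}
Third, $W$ satisfies $\Delta W=\frac s2W-6W^2+2|W|^2I$. With our normalization this is
\begin{equation}\label{eq:weitz}
        \Delta W=F(W),\qquad F(A)=-6A-6A^2+2|A|^2I .
\end{equation}

\section{The uniform gap}\label{sec:gap}

We now show that the mean of $d^2$ has a universal positive lower bound. Lemma~\ref{lem:point} finds in every ball a point at which $d$ is not small. Lemma~\ref{lem:lip} then spreads this over a definite fraction of the ball. No gauge theory is used in this section.

The first lemma is a stable form of the case of Derdzi\'nski's theorem mentioned in the introduction. Define $SO(3)$--invariant polynomials on $\cV$ by
\[
        \Psi_N(A)=N|P(A)|^2-|A|^2,\qquad\text{where}\quad P(A)=\bigl(A+\tfrac12I\bigr)\bigl(A-\tfrac14I\bigr).
\]
Note that $P=0$ and $\Psi_N=-\frac38$ on $\cO$.

\begin{lemma}\label{lem:sub}
There are $N,\eta_0>0$ such that $\Delta\bigl(\Psi_N(W)\bigr)\ge1$ at every point of $M$ where $d\le\eta_0$.
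\end{lemma}

\begin{proof}
By invariance, the chain rule and~\eqref{eq:weitz},
\begin{equation}\label{eq:chain}
        \Delta\bigl(\Psi_N(W)\bigr)=(D\Psi_N)_A\bigl(F(A)\bigr)+\sum_k(\Hess\Psi_N)_A(H_k,H_k),
\end{equation}
where $A=W$ and $H_k=\nabla_{e_k}W$. We study the right side for arbitrary $A\in\cO$ and $H\in\cB$.

Since $P(A)=0$, $|A|^2=\frac38$ and $\tr A^3=-\frac3{32}$, the first term is
\[
        -2\langle A,F(A)\rangle=12|A|^2+12\tr A^3=\tfrac{27}8 .
\]
The second term is $2N\sum_k|DP_A(H_k)|^2-2|H|^2$.

We claim that $\sum_k|DP_A(H_k)|^2$ is positive definite on $\cB$. After rotating the frame we may assume that $A$ is diagonal with entries $(\lambda_1,\lambda_2,\lambda_3)=(-\frac12,\frac14,\frac14)$. Then
\[
        DP_A(H_k)_{ij}=\bigl(\lambda_i+\lambda_j+\tfrac14\bigr)(H_k)_{ij}.
\]
The coefficient is zero if exactly one of $i,j$ equals $1$, and is $\pm\frac34$ otherwise. Suppose that all $DP_A(H_k)$ vanish. Then only the entries $(H_k)_{12}$, $(H_k)_{13}$ and their transposes can be nonzero. Put $v_j=\sum_k(H_k)_{1j}\,e_k$ for $j=2,3$. The equations~\eqref{eq:bianchi} for $j=2,3$ become $\iota_{v_j}\omega_1=0$. As $\omega_1$ is nondegenerate, $v_2=v_3=0$, and so $H=0$. This proves the claim.

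By compactness of $\cO$ we can fix $N$ so that the second term of~\eqref{eq:chain} is at least $|H|^2$ for all $A\in\cO$ and $H\in\cB$. The space $\cB$ does not depend on $A$. Hence, for $A$ within some distance $\eta_0$ of $\cO$, the second term is still nonnegative on $\cB$ and the first is still at least $1$.
\end{proof}

\begin{lemma}\label{lem:point}
For each $\rho\in(0,1]$ there is an $\eta(\rho)>0$ such that every closed ball of radius $\rho$ in $M$ contains a point where $d>\eta(\rho)$.
\end{lemma}

\begin{proof}
Choose $L>0$ so that $|\Psi_N(A)+\frac38|\le L\dist(A,\cO)$ whenever $\dist(A,\cO)\le\eta_0$. Put $\eta=\min\{\eta_0,\rho^2/(40L)\}$, and suppose that $d\le\eta$ on the closed ball of radius $\rho$ about $p$. On this ball $\psi=\Psi_N(W)$ satisfies $\Delta\psi\ge1$ and has oscillation at most $\rho^2/20$.

The ball is not all of $M$, because $\int_M\Delta\psi=0$. So the set where $t=\dist(p,\cdot)$ equals $\rho$ is nonempty. Laplacian comparison gives $\Delta t^2\le2+6t\coth t\le10$ in the sense of distributions on $\{t<1\}$. Thus $\psi-t^2/10$ is subharmonic on $B(p,\rho)$. By the maximum principle there is a point with $t=\rho$ at which $\psi\ge\psi(p)+\rho^2/10$. This contradicts the bound on the oscillation.
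\end{proof}

Next we use Moser iteration, as in the $\varepsilon$--regularity theorem for Einstein metrics~\cite{And,BKN}. With averaged norms it needs no lower bound on volume. For completeness we prove the following version in Appendix~\ref{app:moser}.

\begin{lemma}\label{lem:moser}
Let $B=B(p,r)\subset M$ with $r\le1$. Let $u>0$ be smooth and $V\ge0$ continuous on $M$, with $\Delta u\ge-Vu$ on $B$.
\begin{enumerate}
\item[(i)] There are $\tau,C>0$ such that $r^2\|V\|_{2,B}\le\tau$ implies $\|u\|_{4,B/2}\le C\|u\|_{2,B}$.
\item[(ii)] If $r^2\|V\|_{4,B}\le\Theta$, then $\sup_{B/2}u\le C(\Theta)\|u\|_{2,B}$.
\end{enumerate}
\end{lemma}

Fix a universal $r\in(0,1]$ with $24r^2\le\tau$. Below we use Bishop--Gromov volume comparison freely to pass from an average over a ball to an average over a smaller one.

\begin{lemma}\label{lem:lip}
There is a $\Lambda>0$ such that $|\nabla W|\le\Lambda$ on $B/16$ for every ball $B\subset M$ of radius $r$ with $\|d\|_{2,B}\le1$.
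\end{lemma}

\begin{proof}
For any section $\xi$ of a bundle with a metric connection, Kato's inequality shows that $u=(1+|\xi|^2)^{1/2}$ satisfies $\Delta u\ge-|\Delta\xi|$.

First take $\xi=W$. Since $|F(W)|\le6|W|+6|W|^2\le12u^2$, we may use $V=12u$. By~\eqref{eq:Wd} we have $\|u\|_{2,B}\le2$, so $r^2\|V\|_{2,B}\le\tau$. Lemma~\ref{lem:moser}(i) bounds $\|u\|_{4,B/2}$, and hence $\|V\|_{4,B/2}$. Part (ii), applied on $B/2$, then gives $|W|\le C$ on $B/4$.

Let $\zeta$ be a cutoff supported in $B/4$ and equal to $1$ on $B/8$, with $|\nabla\zeta|\le16/r$. Pairing~\eqref{eq:weitz} with $\zeta^2W$ gives
\[
        \int\zeta^2|\nabla W|^2\le4\int|\nabla\zeta|^2|W|^2+2\int\zeta^2|W|\,|F(W)| ,
\]
and so $\|\nabla W\|_{2,B/8}\le C$.

Now take $\xi=\nabla W$. Let $R$ be the curvature of the bundle of trace-free symmetric endomorphisms of $\Lambda^+$. Commuting derivatives gives
\[
        \Delta\nabla W=\nabla\Delta W+\Ric*\nabla W+R*\nabla W+\nabla R*W,
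\]
where each $*$ is a fixed contraction. Here $\Ric=-3g$, and $R$ is a fixed linear function of $W-I$. In particular $W_-$ does not occur. By~\eqref{eq:weitz} and the bound on $W$, we get $|\Delta\nabla W|\le C|\nabla W|$ on $B/4$. Lemma~\ref{lem:moser}(ii), applied on $B/8$ with $V$ constant, bounds $|\nabla W|$ on $B/16$.
\end{proof}

\begin{prop}\label{p:gap}
There is a universal $c>0$ such that every closed oriented $4$--manifold with $\Ric=-3g$ satisfies $\int_Md^2\ge c\vol M$.
\end{prop}

\begin{proof}
We first show that $\|d\|_{2,B}^2\ge c_1$ for every ball $B=B(p,r)$, with $c_1>0$ universal. We may assume that $\|d\|_{2,B}\le1$. Let $\eta=\eta(r/32)$. Lemma~\ref{lem:point} gives a point $z$ with $\dist(p,z)\le r/32$ and $d(z)>\eta$. Put $t=\min\{r/32,\eta/(2\Lambda)\}$, so that $B(z,t)\subset B/16$.

The distance to $\cO$ is $1$--Lipschitz on $\cV$ and is preserved by parallel transport. Applying Lemma~\ref{lem:lip} along minimal geodesics from $z$, we find that $d\ge\eta/2$ on $B(z,t)$. Since $B\subset B(z,2r)$, volume comparison gives a universal positive lower bound for $\vol B(z,t)/\vol B$. This yields $c_1$.

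Now integrate over the center $p$. If $\dist(p,y)<r$, then $B(y,r)\subset B(p,2r)$, and so $\vol B(y,r)\le D\vol B(p,r)$ with $D$ universal. By Fubini's theorem,
\[
        c_1\vol M\le\int_M d(y)^2\Bigl(\int_{B(y,r)}\frac{\mathrm{d}p}{\vol B(p,r)}\Bigr)\mathrm{d}y\le D\int_Md^2 .\qedhere
\]
\end{proof}

\section{Proofs of Theorem~\ref*{thm:main} and its corollaries}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $s\ge0$, every Seiberg--Witten solution for $g$ is reducible. Then $\ba^+=0$, and the claim is the Hitchin--Thorpe inequality.

Otherwise rescale so that $\Ric=-3g$. This does not change $\ba^+$. By~\eqref{eq:GB}, \eqref{eq:Wd} and Proposition~\ref{p:gap},
\[
        4\pi^2(2\chi+3\sigma)\le\tfrac{15}2\vol M+4\int_Md^2\le\Bigl(\frac{15}{2c}+4\Bigr)\int_Md^2 .
\]
Put $\theta=5\bigl(\frac{15}{2c}+4\bigr)^{-1}$, which lies in $(0,\frac54)$. Lemma~\ref{lem:loss} now gives
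\[
        2(\ba^+)^2\le(3-\theta)(2\chi+3\sigma).
\]
So any positive $\varepsilon\le\frac2{3-\theta}-\frac23$ will do.
\end{proof}

From now on we fix such an $\varepsilon$ with $\varepsilon<\frac29$.

\begin{corollary}\label{cor:blowup}
Let $X$ be a symplectic $4$--manifold with $b_2^+\ge2$ and $c_1^2(X)>0$. If $k>(\frac13-\varepsilon)\,c_1^2(X)$, then $X\#_k\CPb$ admits no Einstein metric.
\end{corollary}

\begin{proof}
We argue as in~\cite{L96}. Let $K$ be the canonical class of $X$ and let $E_1,\dots,E_k$ be the exceptional classes. By Taubes's theorem~\cite{Taubes} and the blow-up formula~\cite{FSblow}, all the classes $K+\sum_i\pm E_i$ are monopole classes. Given a metric, choose the signs so that $K^+\cdot(\pm E_i)^+\ge0$ for each $i$. The resulting class satisfies $(\ba^+)^2\ge(K^+)^2\ge K^2$. If the metric is Einstein, Theorem~\ref{thm:main} gives $c_1^2(X)-k\ge(\frac23+\varepsilon)\,c_1^2(X)$, contrary to the hypothesis.
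\end{proof}

To apply this we take $X$ close to the Bogomolov--Miyaoka--Yau line. Building on Stipsicz's examples~\cite{Stip}, J.~Park~\cite{Park} proved the following.
\begin{itemize}
\item[($*$)] For every $m<9$, all integer pairs $(\chi_h,c_1^2)$ with $0\le c_1^2\le m\chi_h$ and $\chi_h$ sufficiently large are realized by simply connected symplectic $4$--manifolds.
\end{itemize}

\begin{corollary}\label{cor:ratio}
Let $0<\mu<6+9\varepsilon$. If $p$ is odd and sufficiently large, and $\#_p\CP\,\#_\ell\CPb$ satisfies $2\chi+3\sigma\le\mu\chi_h$, then it is homeomorphic to a symplectic $4$--manifold with no Einstein metric. Consequently, every rational $q$ with
\[
        q_0<|q|<1,\qquad\text{where}\quad q_0=\frac{2-9\varepsilon}{6-9\varepsilon}<\frac13,
\]
is the ratio $\sigma/\chi$ of infinitely many pairwise nonhomeomorphic simply connected $4$--manifolds with no Einstein metric.
\end{corollary}

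\begin{proof}
Choose $m<9$ with $(\frac23+\varepsilon)m>\mu$. Put $n=(p+1)/2$, and let $e\le\mu n$ be the value of $2\chi+3\sigma$ on the given connected sum. For large $n$, ($*$) provides a simply connected symplectic $X$ with $\chi_h(X)=n$ and $c_1^2(X)=\lfloor mn\rfloor$, and we have $e<(\frac23+\varepsilon)\,c_1^2(X)$. So Corollary~\ref{cor:blowup} applies with $k=c_1^2(X)-e>0$. The manifold $X\#_k\CPb$ has an odd intersection form with $b_2^+=p$ and $b_2^-=\ell$. By Freedman's theorem~\cite{Freedman} it has the required homeomorphism type.

For the second statement write $|q|=u/v$ with $u,v$ positive integers. For $j\ge1$ take $p=2(v-u)j-1$ and $\ell=2(v+u)j-1$. Then $\chi=4vj$ and $\sigma=-4uj$, so
\[
        \frac{2\chi+3\sigma}{\chi_h}=\frac{8-12|q|}{1-|q|}.
\]
This is less than $6+9\varepsilon$ exactly when $|q|>q_0$. Apply the first statement for all large $j$, and reverse the orientation if $q>0$.
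\end{proof}

One can also stay among complex surfaces. Roulleau and Urz\'ua~\cite{RU} constructed simply connected minimal surfaces of general type with $c_1^2/\chi_h\to9$ and $\chi_h\to\infty$. Applying Corollary~\ref{cor:blowup} to them gives, independently of ($*$), simply connected non-Einstein complex surfaces whose ratios $|\sigma|/\chi$ are dense in $[q_0,1]$.

\begin{remark}\label{rem:barrier}
We explain the bound $\chi\le3|\sigma|+18$ from the introduction. The obstructions of~\cite{L01,IL} apply to $M=X_1\#\cdots\#X_n\#_k\CPb$ with $n\le4$ when $2\chi(M)+3\sigma(M)\le\frac23\sum_jc_1^2(X_j)$. The available simply connected summands satisfy $c_1^2\le9\chi_h$. Also $\chi(M)+\sigma(M)=4\sum_j\chi_h(X_j)-2(n-1)$. Together these give $\chi(M)+3\sigma(M)\le6(n-1)\le18$. By contrast, for fixed $q_0<|q|<\frac13$, the quantity $\chi-3|\sigma|$ in Corollary~\ref{cor:ratio} grows linearly with $\chi$.
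\end{remark}

\begin{remark}\label{rem:KE}
For a complex surface, $\sigma=-\chi/3$ is the line $c_1^2=c_2$, or equivalently $c_1^2=6\chi_h$. Let $S\subset\mathbb{CP}^4$ be a smooth complete intersection of degrees $(j,bj)$ with $j\ge4$ even. It is simply connected and nonspin. Its canonical bundle is ample, so it is K\"ahler--Einstein by the Aubin--Yau theorem. As $j\to\infty$, its ratio $c_1^2/c_2$ tends to $1+b/(b^2+b+1)$. Fix $b$ large. By Corollary~\ref{cor:ratio}, all but finitely many of these surfaces are homeomorphic to manifolds with no Einstein metric. So the phenomenon found by Kotschick~\cite{Kot} persists at slopes $c_1^2/c_2$ bounded away from $1$ from above.
\end{remark}

\section{Small examples}\label{sec:small}

We need two published results. The first is from Baykur~\cite[Section~4]{Bay}. There is a symplectic $4$--manifold $Y$ homeomorphic to $\#_3(S^2\times S^2)$ which contains a symplectic torus $T$ of square zero with simply connected exterior. Knot surgery along $T$ with a knot $J$ gives a manifold $Y_J$ homeomorphic to $Y$, and its Seiberg--Witten invariant is that of $Y$ multiplied by the Alexander polynomial $\Delta_J(\exp 2T)$~\cite{FSknot}. Here $T$ also denotes the Poincar\'e dual of the torus.

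The second is Bauer's connected sum theorem~\cite{Bauer}, in the form used by Ishida and LeBrun~\cite{IL}. For $j=1,\dots,n$, let $X_j$ be simply connected with $b_2^+\equiv3\pmod4$, and let $K_j$ be a class with odd Seiberg--Witten invariant and $K_j^2=2\chi(X_j)+3\sigma(X_j)$. Suppose that $n\le3$, or that $n=4$ and $\sum_jb_2^+(X_j)\equiv4\pmod8$. Then all the classes $\sum_jK_j+\sum_i\pm E_i$ are monopole classes of $X_1\#\cdots\#X_n\#_k\CPb$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $n=3$ or $4$, put $k=\ell-3n$, and let $J$ be a fibered knot of genus $h$. By Freedman's theorem,
\[
        M_h=Y_J\,\#_{n-1}Y\,\#_k\CPb
\]
is homeomorphic to $\#_{3n}\CP\,\#_\ell\CPb$. It has $2\chi+3\sigma=12n+4-k$.

Let $K$ be the canonical class of $Y$. Since $K\cdot T=T^2=0$, every class $K+2iT$ has square $16$. The Laurent polynomial $\sum_i\mathrm{SW}_Y(K+2iT)\,t^i$ is nonzero modulo $2$ by~\cite{Taubes}. Knot surgery multiplies it by $\Delta_J(t)$, which is monic of span $2h$. So there are integers $i,i'$ with $i'-i\ge2h$ for which $K+2iT$ and $K+2i'T$ have odd invariant on $Y_J$. Combining either class with $K$ on each copy of $Y$ and with $\sum\pm E_j$ gives monopole classes of $M_h$ of square $16n-k$.

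For any metric we can choose the signs, as in Corollary~\ref{cor:blowup}, so that $(\ba^+)^2\ge16n$. An Einstein metric would therefore force $12n+4-k>32n/3$. This fails for $n=3$, $k\ge8$ and for $n=4$, $k\ge10$, which are the two cases of the theorem.

It remains to distinguish infinitely many of the $M_h$. On a fixed manifold with a fixed metric, \eqref{eq:lebrun} bounds $\ba^+$ for all monopole classes. If $\ba^2$ is prescribed, then $\ba^-$ is bounded as well. Hence there are only finitely many monopole classes of square $16n-k$. The largest divisibility of a nonzero difference of two of them is thus a finite invariant of the oriented smooth manifold. For $M_h$ it is at least $4h$. Since the signature is nonzero, any diffeomorphism between two of the $M_h$ preserves orientation. So infinitely many diffeomorphism types occur.
\end{proof}

\begin{remark}[What signature zero would require]\label{rem:zero}
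The manifold $\#_4Y$ has signature zero and $2\chi+3\sigma=52$, and it has a monopole class of square $64$. It would admit no Einstein metric if Theorem~\ref{thm:main} held with a coefficient greater than $\frac{13}{16}$. Bounding the left side of~\eqref{eq:lebrun} by a multiple of $2\chi+3\sigma$, as we have done, cannot give a coefficient greater than $\frac34$. Indeed, on a real hyperbolic manifold that integral equals $\frac43\cdot32\pi^2(2\chi+3\sigma)$. To reach signature zero along these lines one would have to use the Einstein condition to improve~\eqref{eq:lebrun} itself.
\end{remark}

\appendix
\section{The mean value inequality}\label{app:moser}

We use Saloff-Coste's Sobolev inequality~\cite[Theorem~3.1]{SC}. On a complete $4$--manifold with $\Ric\ge-3g$, for every ball $B$ of radius $r\le1$ and every Lipschitz function $f$ compactly supported in $B$,
\[
        \|f\|_{4,B}^2\le C\bigl(r^2\|\nabla f\|_{2,B}^2+\|f\|_{2,B}^2\bigr).
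\]

\begin{proof}[Proof of Lemma~\ref{lem:moser}]
All norms below are averaged over $B$. Let $q\ge2$ and $v=u^{q/2}$, and let $0\le\zeta\le1$ be a Lipschitz cutoff supported in $B$. Multiply $\Delta u\ge-Vu$ by $\zeta^2u^{q-1}$ and integrate by parts to get
\[
        \frac{4(q-1)}{q^2}\int\zeta^2|\nabla v|^2\le\int V\zeta^2v^2+\frac4q\int\zeta v\,|\nabla v|\,|\nabla\zeta| .
\]
Since $4(q-1)/q^2\ge2/q$, this gives $\int\zeta^2|\nabla v|^2\le q\int V\zeta^2v^2+4\int v^2|\nabla\zeta|^2$. The Sobolev inequality then yields
\begin{equation}\label{eq:step}
        \|\zeta v\|_4^2\le C_1q\,\bigl(r^2\|V\zeta^2v^2\|_1+r^2\|v\nabla\zeta\|_2^2+\|\zeta v\|_2^2\bigr).
\end{equation}

For (i), take $q=2$ and $\tau=1/(4C_1)$. H\"older's inequality gives $r^2\|V\zeta^2v^2\|_1\le\tau\|\zeta v\|_4^2$, so the first term on the right can be absorbed. Choosing $\zeta=1$ on $B/2$ with $|\nabla\zeta|\le4/r$ and using volume comparison proves (i).

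For (ii), H\"older's inequality gives
\[
        r^2\|V\zeta^2v^2\|_1\le\Theta\|\zeta v\|_{8/3}^2\le\Theta\|\zeta v\|_2\|\zeta v\|_4 .
\]
With Young's inequality, \eqref{eq:step} becomes $\|\zeta v\|_4^2\le C(\Theta)\,q^2\bigl(r^2\|v\nabla\zeta\|_2^2+\|\zeta v\|_2^2\bigr)$. For $j\ge0$ put $q_j=2^{j+1}$ and $r_j=(1+2^{-j})r/2$, and let
\[
        N_j=\Bigl(\frac1{\vol B}\int_{B(p,r_j)}u^{q_j}\Bigr)^{1/q_j}.
\]
Take $q=q_j$, and take $\zeta$ supported in $B(p,r_j)$ and equal to $1$ on $B(p,r_{j+1})$, with $|\nabla\zeta|\le2^{j+3}/r$. After enlarging $C(\Theta)$ we obtain $N_{j+1}\le\bigl(C(\Theta)16^j\bigr)^{1/q_j}N_j$. The product of these factors converges. Letting $j\to\infty$ bounds $\sup_{B/2}u$ by a constant depending only on $\Theta$ times $N_0=\|u\|_{2,B}$.
\end{proof}

\end{document}
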